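\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\ol}{\overline}
\nc{\wt}{\widetilde}
\nc{\BC}{\mathbb C}
\nc{\BZ}{\mathbb Z}
\nc{\BP}{\mathbb P}
\nc{\CA}{\mathcal A}
\nc{\CB}{\mathcal B}
\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}
\nc{\CI}{\mathcal I}
\nc{\CK}{\mathcal K}
\nc{\CL}{\mathcal L}
\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}
\nc{\CZ}{\mathcal Z}
\nc{\fg}{\mathfrak g}
\nc{\fq}{\mathfrak q}
\nc{\fs}{\mathfrak s}
\nc{\fu}{\mathfrak u}
\nc{\chG}{{\check G}}
\nc{\chH}{{\check H}}
\nc{\chM}{{\check M}}
\nc{\chT}{{\check T}}
\nc{\chA}{{\check A_0}}
\nc{\chrho}{\check\rho}
\nc{\oX}{\mathring X}
\nc{\Gr}{\on{Gr}}
\nc{\Grb}{\ol{\on{Gr}}{}}
\nc{\Bun}{\on{Bun}}
\nc{\IC}{\on{IC}}
\nc{\Hom}{\on{Hom}}
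\nc{\End}{\on{End}}
\nc{\Rep}{\on{Rep}}
\nc{\Spec}{\on{Spec}}
\nc{\gr}{\on{gr}}
\nc{\id}{\on{id}}
\nc{\tp}{{\on{top}}}
\nc{\catp}{\mathbf P}
\nc{\la}{\langle}
\nc{\ra}{\rangle}

\begin{document}

\title[Varieties of arbitrary complexity]
{Hecke operators on quasimaps\\ into varieties of arbitrary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a connected reductive group $G$ over $\BC$ and an affine $G$-variety $X$ with a dense orbit, and let $Z$ be the space of meromorphic quasimaps from a curve into $X$. Gaitsgory and Nadler computed the effect of Hecke operators on the basic intersection cohomology sheaf of $Z$ when $X$ is horospherical.

We compute it for every $X$, spherical or not. The answer is a sum of shifted intersection cohomology sheaves indexed by central invariant valuations. The multiplicities are those of restriction from the dual group $\chG$ to a connected reductive subgroup $\chH$ whose simple coroots are the spherical roots of $X$. Thus the subgroup of $\chG$ constructed combinatorially by Knop and Schalke has a Tannakian meaning in any complexity. The horospherical formula is the case where $\chH$ is a torus.
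\end{abstract}

\maketitle

\section{Introduction}

Fix a connected reductive group $G$ over $\BC$, a smooth connected projective curve $C$, and an affine $G$-variety $X$ with a dense orbit $\oX\simeq G/S$. We study the space $Z$ of meromorphic quasimaps from $C$ into $X$, introduced by Gaitsgory and Nadler \cite{GN09,GN10} as a substitute for the loop space of $X$. Its points are triples
$$
(c\in C,\ \CP_G\in\Bun_G,\ \sigma:C\setminus c\to \CP_G\times^G X)
$$
in which the section $\sigma$ generically takes values in $\oX$. Modifying the bundle at $c$ gives Hecke operators on sheaves on $Z$, indexed by representations of the dual group $\chG$.

The main theorem of \cite{GN09} describes the action of these operators on the basic sheaf of $Z$ when $X$ is horospherical, that is, when $S$ contains a maximal unipotent subgroup of $G$. Our purpose is to remove this hypothesis. We assume nothing about $S$ or about the singularities of $X$. In particular the complexity of $X$, which is the codimension of a general orbit of a Borel subgroup, is arbitrary.

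We begin by recalling what is known in complexity zero. We then state the theorem, outline its proof, and fix conventions.

\subsection{Background}

Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, and let $\Lambda\supset\Lambda^+$ be the coweights and the dominant coweights. Let $\Xi$ be the group of weights of $B$-eigenfunctions in $\BC(X)$, and consider the projection
$$
q:\Lambda\to\Lambda_{A_0}=\Lambda/\Xi^\perp .
$$
The target is the character lattice of a subtorus $\chA\subset\chT$. Let $M\supset T$ be the Levi subgroup whose coroots are those killed by $q$. The sum $2\chrho_M$ of its positive roots is a cocharacter of $\chT$.

When $X$ is horospherical, each $\kappa\in\Lambda_{A_0}$ labels a stratum $Z^\kappa\subset Z$. Write $\IC_Z^{\leq\kappa}$ for the intersection cohomology sheaf of its closure, and $H^\lambda_G$ for the Hecke operator attached to the irreducible representation $V^\lambda_\chG$.

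\begin{thm}[\cite{GN09}]\label{thmGN}
If $X$ is horospherical, then for $\lambda\in\Lambda^+$,
$$
H^\lambda_G(\IC_Z^{\leq0})\simeq\bigoplus_{\mu\in\Lambda}
\IC_Z^{\leq q(\mu)}\otimes\Hom_\chT(V^\mu_\chT,V^\lambda_\chG)[\la2\chrho_M,\mu\ra].
$$
\end{thm}

This is deduced from results of Braverman and Gaitsgory \cite{BG02} on Drinfeld's compactifications. For spherical $X$, the companion paper \cite{GN10} shows that the sheaves generated from $\IC_Z^{\leq0}$ form the category of representations of a subgroup of $\chG$. It conjectures that the Weyl group of this subgroup is the little Weyl group of $X$. For symmetric varieties see \cite{N05,CY}, and for further work on spherical varieties see \cite{SW22,BZSV}.

On the combinatorial side, sphericity is not needed. Let $\Lambda_X^+$ be the set of $\kappa\in\Lambda_{A_0}$ for which $\BC(X)$ has a $G$-invariant valuation $v$, trivial on $\BC$, with
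$$
v(\varphi)=-\la\chi_\varphi,\kappa\ra
$$
for every $B$-eigenfunction $\varphi$ of weight $\chi_\varphi$. Such valuations are called central. By results of Brion \cite{Br90} and Knop \cite{K93,K94},
\begin{equation}\label{eqcone}
\Lambda_X^+=\{\kappa\in\Lambda_{A_0}:\la\gamma,\kappa\ra\geq0\text{ for all }\gamma\in\Sigma\}
\end{equation}
for a linearly independent set $\Sigma\subset\Xi\otimes\mathbb Q$ of spherical roots. Their reflections generate the little Weyl group $W_X$. Following Sakellaridis and Venkatesh \cite{SV17}, we scale the spherical roots to be primitive in the root lattice of $G$. Knop and Schalke \cite{KS17} constructed a subgroup of $\chG$ with simple coroots $\Sigma$ for every $G$-variety. To our knowledge it has not been related to the Hecke operators on $Z$ for general $X$.

The methods of \cite{GN10} rest on the fact that for spherical $X$, loops in $\oX$ are classified up to gauge equivalence by invariant valuations \cite{LV83}. In positive complexity loops have moduli, and there are non-central valuations as well. It is then not even clear which substacks of $Z$ should support the summands of $H^\lambda_G(\IC_Z^{\leq0})$.

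\subsection{Main result}

The local structure theorem provides a subvariety $Y\subset\oX$ which meets a general orbit of the unipotent radical of $B$ in one point (Section~\ref{sslocal}). For $\kappa\in\Lambda_X^+$, let $Z^\kappa\subset Z$ consist of the quasimaps which take values in $\oX$ on all of $C\setminus c$, and whose loop at $c$ lies in
$$
G(\CO)\,t^\kappa\, Y(\CO),\qquad \CO=\BC[[t]].
$$
These are disjoint locally closed substacks, and $Z^0=C\times\Bun_S$. Let $\IC_Z^{\leq\kappa}$ be the intersection cohomology sheaf of the closure of $Z^\kappa$. For a representation $V$ of $\chG$, let $V(n)$ be the subspace of weight $n$ for $2\chrho_M$.

\begin{thm}\label{thmmain}
Let $X$ be any affine $G$-variety with a dense orbit. There is a connected reductive subgroup $\chH\subset\chG$, commuting with $2\chrho_M$, with maximal torus $\chA$ and simple coroots $\Sigma$, such that for all $\lambda\in\Lambda^+$ and $\theta\in\Lambda_X^+$,
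$$
H^\lambda_G(\IC_Z^{\leq\theta})\simeq
\bigoplus_{\kappa\in\Lambda^+_X}\bigoplus_{n\in\BZ}
\IC_Z^{\leq\kappa}\otimes
\Hom_\chH\bigl(V^\kappa_\chH,\,V^\theta_\chH\otimes V^\lambda_\chG(n)\bigr)[n].
$$
\end{thm}

Explicitly, if $\rho_X$ is half the sum of the positive roots of $\chH$, then $\IC_Z^{\leq\kappa}[n]$ has multiplicity
$$
\sum_{w\in W_X}\on{sgn}(w)\sum_{\mu}\dim\Hom_\chT(V^\mu_\chT,V^\lambda_\chG),
$$
where $\mu$ runs over the coweights with $q(\mu)=w(\kappa+\rho_X)-(\theta+\rho_X)$ and $\la2\chrho_M,\mu\ra=n$. The space $\Xi\otimes\mathbb Q$ and the group $W_X$ can be computed from $S$ by the algorithms of \cite{Lo10}.

For horospherical $X$ the set $\Sigma$ is empty, and the case $\theta=0$ is Theorem~\ref{thmGN}. At the other extreme, $X=G$ gives $\chH=\chG$ and the tensor product rule of the geometric Satake correspondence. We show in Section~\ref{scompl} that $\chH$ is always conjugate to the subgroup of \cite{KS17}.

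The proof constructs $\chH$ before anything is known about the summands. In Sections~\ref{sstacks} and~\ref{sfusion} we use fusion to produce a commutative $\chG$-algebra with no nontrivial invariant ideals, which must be $\BC[\chG/\chH]$. In Section~\ref{sconv} we compute only the part of a convolution having the largest pole, and show that this determines $\chH$ and all the summands. Neither Theorem~\ref{thmGN} nor a degeneration of $X$ is used.

The fusion product follows \cite{BD,MV07,GN10}, and our local sheaves are a variant of the generic-Hecke equivariant sheaves of \cite{GN10}. The comparison of local and global deformations is of the kind made in \cite{BNS16}. The commutative algebra is a relative of the Plancherel algebra of \cite{BZSV}. The use of characters of $S$ to fix the lengths of roots is suggested by the treatment of spherical varieties in \cite{SV17}.

\subsection{Notation}

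Put $\CK=\BC((t))$. Let $U$ be the unipotent radical of $B$, let $P=MB$, and let $U_P$ be the unipotent radical of $P$. The coroot of a root $\beta$ of $G$ is $\beta^\vee$. We abbreviate $V^\lambda=V^\lambda_\chG$, and write $V^\lambda_\chM\subset V^\lambda$ for the $\chM$-submodule generated by a highest weight vector. The closures of the orbits through $t^\lambda$ in the affine Grassmannians of $G$ and $M$ are $\Grb^\lambda$ and $\Grb^\lambda_M$. The pole order of an element of $\CK$ is the negative of its valuation.

Sheaves have coefficients in $\BC$. The intersection cohomology sheaf of a reducible stack is the sum of those of its components. The stalk $\CF_z$ of a complex means its total cohomology at $z$.

\subsection{Sheaves and Hecke correspondences}

To avoid signs, we keep track of the parity of shifts. A \emph{split complex} is a complex with a given locally finite decomposition $\CF=\bigoplus\CF_i[-i]$, where each $\CF_i$ is a direct sum of intersection cohomology sheaves of local systems. Put $\CF^\flat=\bigoplus\CF_i$. A \emph{morphism} of split complexes is a map of the perverse sheaves $\CF^\flat$ which preserves the parity of $i$. Locally it is a finite sum of maps $\CF\to\CF'[2n]$, so it acts on stalks and on direct images. When the decomposition theorem \cite{BBD} applies to a complex $\CG$, we write $\gr\CG$ for the split complex $\bigoplus{}^pH^i(\CG)[-i]$.

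For $V\in\Rep(\chG)$, let $\CA_V$ be the corresponding spherical sheaf on the affine Grassmannian, shifted so that its stalks are even. For a collection $V_I=(V_i)_{i\in I}$ there is a fusion sheaf $\CA_{V_I}$ on the Beilinson--Drinfeld Grassmannian \cite[\S5]{MV07}. It is universally locally acyclic (ULA) over $C^I$ and is an external product off the diagonals. Restricting it to a diagonal amounts to tensoring representations. With our shifts, the geometric symmetry of fusion is the symmetry of $\Rep(\chG)$; this is the sign rule of \cite[\S6]{MV07}.

Suppose $z\in Z$ has loop $y\in\oX(\CK)$ in some trivialization at $c$. For $h\in G(\CK)/G(\CO)$ we write $h^{-1}z$ for the modification with loop $h^{-1}y$. The operator $H^\lambda_G$ is convolution with the perverse sheaf $\CA^\flat_{V^\lambda}$. We orient it so that the stalk of $H^\lambda_G(\CF)$ at $z$ is the cohomology of $\Grb^\lambda$ with coefficients in the tensor product of $\CA^\flat_{V^\lambda}$ and the pullback of $\CF$ under $h\mapsto h^{-1}z$.

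We use the following facts from \cite[\S3]{MV07}. The orbit $U(\CK)t^\mu$ meets $\Grb^\lambda$ only if $\mu$ is a weight of $V^\lambda$, and its closure is the union of the orbits $U(\CK)t^\nu$ with $\nu\leq\mu$. The compactly supported cohomology of $\CA^\flat_{V^\lambda}$ on it is the $\mu$-weight space of $V^\lambda$, placed in degree $\la2\chrho_G,\mu\ra$. Note also that the component of $\Gr_M$ through $t^\lambda$ meets $\Grb^\lambda$ in $\Grb^\lambda_M$.

\begin{lem}\label{lemMV}
The restriction map
$$
V^\lambda=H^*(\Grb^\lambda,\CA_{V^\lambda})\to H^*(\Grb^\lambda_M,\CA_{V^\lambda})
$$
is surjective. Up to a shift, its target has the graded dimension of $V^\lambda_\chM$ graded by $2\chrho_M$.
\end{lem}

\begin{proof}
Let $\Omega\subset\Grb^\lambda$ be the open subset cut out by the orbits $U(\CK)t^\mu$ with $\mu$ a weight of $V^\lambda_\chM$. By parity, $H^*_c(\Omega,\CA_{V^\lambda})$ injects into $V^\lambda$ and has the stated graded dimension. Now apply duality, and use that a central cocharacter of $M$ contracts $\Omega$ to $\Grb^\lambda_M$.
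\end{proof}

\section{Affine $G$-varieties}

\subsection{Local structure}\label{sslocal}

From now on an \emph{eigenfunction} is a nonzero $\varphi\in\BC[X]$ with $\varphi(b^{-1}x)=\chi_\varphi(b)\varphi(x)$ for $b\in B$. Choose eigenfunctions $f_0,\dots,f_r$ whose weights generate $\Xi$, with $f_0$ vanishing on $X\setminus\oX$. Put
$$
f=f_0\cdots f_r,\qquad\chi=\chi_f .
$$
The weight $\chi$ is dominant, and the coroots orthogonal to it are those of $M$.

\begin{thm}[\cite{BLV86}, {\cite[\S2]{K94}}]\label{thmLST}
There is a closed $M$-stable subvariety $Y\subset X_f$ for which the action map $U_P\times Y\to X_f$ is an isomorphism. The subalgebra $\BC[U_P]\subset\BC[X_f]$ is generated by the functions $\xi f/f$ with $\xi\in\fg$.
\end{thm}

The highest weights of $M$ in $\BC[Y]$ lie in $\Xi$. Hence $[M,M]$ acts trivially on $Y$, and $\BC[Y]=\BC[X]^U[f^{-1}]$. Coweights in the kernel of $q$ also act trivially, so $t^\kappa$ acts on $Y(\CK)$ for $\kappa\in\Lambda_{A_0}$.

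\subsection{Loops}

For $y\in\oX(\CK)$ and an eigenfunction $\varphi$, let $d_y(\varphi)$ be the largest pole order of $\psi(y)$, for $\psi$ in the $G$-span of $\varphi$. It depends only on $G(\CO)y$. It equals the pole order of $\varphi(gy)$ for general $g\in G$, and so it is additive in $\varphi$. If $\psi$ has weight $\nu$, then $\psi(t^\lambda y)=t^{-\la\nu,\lambda\ra}\psi(y)$. Therefore, for $\lambda\in\Lambda^+$ and $g\in G(\CO)$,
\begin{equation}\label{eqgrow}
d_{t^\lambda gy}(\varphi)\leq d_y(\varphi)+\la\chi_\varphi,\lambda\ra,
\quad\text{with equality for general }g\in G.
\end{equation}

Put $d(y)=d_y(f)$. Call $y$ \emph{adapted} if $f(y)$ has pole order exactly $d(y)$, and \emph{normal} if in addition $y\in Y(\CK)$. By Theorem~\ref{thmLST}, an adapted loop lies in $U_P(\CO)Y(\CK)$. Thus every $G(\CO)$-orbit contains a normal loop.

\begin{lem}\label{lemfiber}
Let $y$ be normal and $\lambda\in\Lambda^+$. For $h\in\Grb^\lambda$ we have
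$$
d(h^{-1}y)\geq d(y)-\la\chi,\lambda\ra .
$$
Equality holds if and only if $h\in\Grb^\lambda_M$ and $t^{-\lambda}y$ is normal. For $h\in\Grb^\lambda_M$, the loop $h^{-1}y$ lies in $G(\CO)t^{-\lambda}y$.
\end{lem}

\begin{proof}
The last assertion holds because $M$ acts on $Y$ through $M/[M,M]$. Represent $h$ by $p\in U(\CK)t^\mu$. Then $f(p^{-1}y)$ has pole order $d(y)-\la\chi,\mu\ra$, and $\mu\leq\lambda$. This gives the inequality.

Equality forces $p^{-1}y$ to be adapted and $\lambda-\mu$ to be a sum of coroots of $M$. Write $p=mu$ with $m\in M(\CK)$ and $u\in U_P(\CK)$. Since $m^{-1}y\in Y(\CK)$ and $u^{-1}m^{-1}y$ is adapted, $u$ lies in $U_P(\CO)$. So $h$ lies in the component of $\Gr_M$ through $t^\lambda$, and hence in $\Grb^\lambda_M$. For such $h$, equality says precisely that $t^{-\lambda}y$ is adapted.
\end{proof}

For $\kappa\in\Lambda_X^+$, we say that a loop has \emph{type} $\kappa$ if it lies in $G(\CO)t^\kappa Y(\CO)$. The loops of type $0$ form $\oX(\CO)$. In positive complexity a loop need not have a type.

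\begin{lem}\label{lemtype}
(1) An element $\kappa\in\Lambda_{A_0}$ lies in $\Lambda_X^+$ if and only if $d_{t^\kappa x}(\varphi)\leq\la\chi_\varphi,\kappa\ra$ for all $x\in Y$ and all eigenfunctions $\varphi$. In particular $\Lambda_X^+$ contains $0$ and is stable under adding $q(\Lambda^+)$.

(2) Let $\kappa\in\Lambda_X^+$. A loop $y$ has type $\kappa$ if and only if $d_y(\varphi)\leq\la\chi_\varphi,\kappa\ra$ for all $\varphi$, with equality for $\varphi=f$. The normal loops of type $\kappa$ are the elements of $t^\kappa Y(\CO)$. A loop has at most one type.
\end{lem}

\begin{proof}
Let $\kappa$ correspond to the valuation $v$, and let $N\subset\BC[X_f]$ be the subspace where $v\geq n$. It is $P$-stable, and it is a $\BC[U_P]$-module because $v(\xi f/f)\geq0$. Hence $N=\BC[U_P]\otimes N^{U_P}$. The space $N^{U_P}\subset\BC[Y]$ is spanned by $B$-eigenvectors, and these have valuation at least $n$ at every $y\in t^\kappa Y(\CO)$. The same then holds for all of $N$. Taking $n=v(\varphi)$ gives $d_y(\varphi)\leq\la\chi_\varphi,\kappa\ra$. Moreover $f(y)$ has pole order $\la\chi,\kappa\ra$, so $y$ is normal. This proves necessity in (1) and (2).

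If the inequalities in (1) hold, the $t$-adic order of $\psi(gt^\kappa x)$ at the generic point $(g,x)$ of $G\times Y$ is the required valuation. The last statement of (1) follows from \eqref{eqgrow}.

If a normal loop $y$ satisfies the conditions in (2), then every element of $\BC[X]^U[f^{-1}]$ is integral at $t^{-\kappa}y$, so $y\in t^\kappa Y(\CO)$. Finally, equality for $f$ forces equality for each $f_i$, and this determines $\kappa$.
\end{proof}

\subsection{Spherical roots and the generic stabilizer}

This subsection is used only to determine the lengths of the roots of $\chH$. Let $\gamma\in\Sigma$, and let $J$ be the set of simple roots occurring in $\gamma$. Since $X$ is affine, $P$ is the stabilizer of a general $B$-orbit \cite[\S\S2--3]{K94}. By \cite[\S5]{KS17}, which applies in any complexity, $\gamma$ then appears in the following list. We use Bourbaki's coordinates, with $D_2=A_1\times A_1$ and $D_3=A_3$.
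$$
\begin{array}{l|l|l}
J&\gamma&\text{roots of $J$ not in $M$}\\ \hline
A_n,\ n\geq1&e_1-e_{n+1}&\{\alpha_1,\alpha_n\}\\
B_n,\ n\geq2&e_1&\{\alpha_1\}\text{ or }\{\alpha_1,\alpha_n\}\\
B_3&e_1+e_2+e_3&\{\alpha_3\}\\
C_n,\ n\geq3&e_1+e_2&\{\alpha_2\}\text{ or }\{\alpha_1,\alpha_2\}\\
D_n,\ n\geq2&2e_1&\{\alpha_1\}\text{ if }n\geq3,\text{ both if }n=2\\
F_4&e_1&\{\alpha_4\}\\
G_2&2\alpha_1+\alpha_2&\{\alpha_1\}\\
G_2&\alpha_1+\alpha_2&\{\alpha_1,\alpha_2\}
\end{array}
$$
Since $\gamma$ is orthogonal to the coroots of $M$, a root of $M$ is either supported in $J$ or orthogonal to $J$.

\begin{prop}\label{propchar}
Suppose $\beta\neq\beta'$ are positive roots supported in $J$ with
$$
q(\beta^\vee)=q(\beta'^\vee),\qquad\la\gamma,\beta^\vee\ra=1,\qquad
\la\chrho_M,\beta^\vee\ra=\la\chrho_M,\beta'^\vee\ra=0 .
$$
Then there are a point $x\in Y$, a character $\epsilon$ of its stabilizer, and a coweight $\zeta$ in the span of $\beta^\vee-\beta'^\vee$ and the coroots of $M$, such that $\la\epsilon,\zeta\ra\neq0$.
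\end{prop}

Note that $q(\zeta)=0$, so $\zeta$ does lie in the stabilizer of $x$.

\begin{proof}
{\em Step 1.} The strictly dominant weight $\chi+\varepsilon\chrho_M$, for small $\varepsilon>0$, takes the same value on $\beta^\vee$ and $\beta'^\vee$. So these coroots are incomparable in the dominance order. We go through the list.

For $A_1$, $D_n$ and the line $B_3$, all pairings of $\gamma$ with coroots are even. For $B_n$, the coroots with pairing $1$ are $e_1\pm e_j$, and they form a chain. For $C_n$, the only such coroots that can be orthogonal to $\chrho_M$ are $e_1$ and $e_2$, which are comparable. For $F_4$, the weight $5e_2+3e_3+e_4$, which is the restriction of $2\chrho_M$, is odd on all such coroots. For $G_2$, the only incomparable positive coroots are the simple ones, and $\gamma$ takes different values on them.

Hence $J$ has type $A_n$ with $n\geq2$, and $\{\beta,\beta'\}=\{e_1-e_j,\,e_j-e_{n+1}\}$ with $2j=n+2$. We take
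$$
\zeta=\sum_{i=2}^n(e_1+e_{n+1}-2e_i).
$$

{\em Step 2.} Let $Q\supset B$ be the parabolic subgroup with simple roots $J$. It acts on $\BP^n=\BP(E_0\oplus E_1)$, where $E_0=\la e_2,\dots,e_n\ra$ and $E_1=\la e_1,e_{n+1}\ra$. We claim that for $x\in Y$, the stabilizer algebra $\fq_x$ has exactly one fixed point in $\BP^n$.

Let a superscript $\pm$ denote the part of positive or negative weight for $\zeta$. Since $\fg/\fg_x=\fu_P\oplus T_xY$ and $\zeta$ acts trivially on $Y$, we have $\fg^\pm=\fu_P^\pm\oplus\fg_x^\pm$. Hence $\fq^\pm=\fu_P^\pm\oplus\fq_x^\pm$. The kernel of $\fq^\pm\to\mathfrak{pgl}_{n+1}$ lies in $\fu_P$, because the roots of $M$ not supported in $J$ have weight zero. So the images of $\fq_x^+$ and $\fq^-_x$ are complements to the image of $\fu_P$ in $\Hom(E_0,E_1)$ and $\Hom(E_1,E_0)$.

These images are stable under $SL(E_0)$, which fixes $x$. They therefore have the form $\Hom(E_0,\ell)$ and $\Hom(E_1/\ell',E_0)$ for lines $\ell,\ell'\subset E_1$. They consist of nilpotent operators with common kernel $\ell'$, and the weight zero part of $\fq_x$ normalizes them. So $\ell'$ is the unique fixed point.

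Sending a point to the fixed point of its stabilizer algebra defines a $Q$-equivariant morphism $X'\to\BP^n$ on a dense open $Q$-stable subset $X'\subset QY$. Pull back the canonical bundle of $\BP^n$ and extend it to the smooth variety $\oX$. Some power of the extension has a $G$-linearization. On $X'$ the two resulting $SL_{n+1}$-linearizations agree, since $SL_{n+1}$ is semisimple. For $x\in Y\cap X'$, let $\epsilon$ be the character by which the stabilizer acts on the fiber. As $\zeta$ acts nontrivially on $\ell'\subset E_1$, we have $\la\epsilon,\zeta\ra\neq0$.
\end{proof}

\section{Ind-stacks}\label{sstacks}

\subsection{Quasimaps and strata}

For a finite set $I$, let $Z_I$ be the ind-stack of quasimaps $(c_I,\CP_G,\sigma)$ with poles allowed at marked points $c_i$, $i\in I$. Embed $X$ in a representation $E$ of $G$. Requiring $\sigma$ to be a section of $E_{\CP_G}(\sum N_ic_i)$ defines a closed substack $Z_I^N$, which is algebraic and locally of finite type.

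A \emph{defect} of a quasimap is an unmarked point at which $\sigma$ leaves $\oX$. The \emph{singular set} consists of the marked points and the defects. Away from it, $\sigma$ is a reduction of $\CP_G$ to an $S$-bundle $\CP_S$. We call the quasimap \emph{unramified} if the induced $\pi_0(S)$-bundle has trivial monodromy around each singular point. This condition is closed in the classical topology, is unchanged by modifications of $\CP_G$, and holds on every $Z^\kappa$.

For $z\in Z$, define $d_z(\varphi)$ and $d(z)$ using the loop at $c$. Upper bounds on these numbers are closed conditions. Let $Z_{(d)}$ be the locus of defect-free quasimaps with $d(z)=d$. It is open in the locus $d(z)\leq d$. Indeed, there the $G$-span of $f$ gives a regular section of a vector bundle on $C$, and $Z_{(d)}$ is where this section has no zeros. By Lemma~\ref{lemtype}, the $Z^\kappa$ are disjoint, and $Z^\kappa$ is closed in $Z_{(\la\chi,\kappa\ra)}$.

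Let $\CI^\kappa$ be the split complex obtained by shifting each summand of $\IC_Z^{\leq\kappa}$ so that its generic stalk is $\BC$ in degree $0$. Put $\CI=\CI^0$. It is the pullback to $C\times Z_\emptyset\subset Z$ of the analogous sheaf $\CI_\emptyset$ on the closure of $\Bun_S$ in $Z_\emptyset$.

\subsection{Matchings}

We now make precise the idea that the geometry of $Z_I$ depends only on germs at the singular set.

Let $I=I_1\sqcup\dots\sqcup I_k$, with empty parts allowed. The corresponding \emph{model} is the open substack
$$
\CZ\subset Z_{I_1}\times\dots\times Z_{I_k}
$$
where the $k$ singular sets are pairwise disjoint. The union $F\subset C$ of these sets is the singular set of a point of $\CZ$. Using the $j$th quasimap near the $j$th singular set, such a point gives a germ of a pair $(\CP_G,\sigma)$ along $F$.

A \emph{family} is a map from a germ of a complex analytic space $(\CB,b)$ to the analytification of some $\CZ^N$. By GAGA this is the same as a holomorphic family of quasimaps. It is a \emph{chart} if it is smooth over $\CZ^N$. We always take $N$ sufficiently large for the sheaves at hand.

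Consider two families over $\CB$, possibly in different models, with the same marked points and the same singular set $F$ at $b$. A \emph{matching} between them is an isomorphism between their holomorphic germs along $\{b\}\times F\subset\CB\times C$. It induces matchings at all nearby points of $\CB$.

\begin{prop}\label{propmatch}
(1) Given a partition of the singular set of an unramified quasimap, there is a matching point in the corresponding model whose factors have these parts as their singular sets.

(2) Every matching of families is pulled back from a matching of charts. Any two such extensions of a matching of points are pulled back from a third.

(3) The sheaves $\CI^\kappa$ are ULA over $C$.
\end{prop}

\begin{proof}
For (1), the $S$-bundle on a small punctured disk around a singular point reduces to the identity component of $S$, and so is holomorphically trivial. We may therefore glue any subset of the germs to the trivial $S$-bundle on the rest of $C$.

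For the other parts we need a lemma. Consider a germ $y$ of data $(c_I,\CP_G,\sigma)$ along $\{b\}\times F\subset\CB_1\times C$, with poles bounded by $N$. Call it \emph{versal} if the completion of $\CB_1$ at $b$ is formally smooth over the groupoid of deformations of $y_b$ on the formal neighborhood of $F$.

\begin{lem}\label{lemversal}
The germ of a chart along its singular set is versal. Conversely, let $y$ be a versal germ over $\CB_1$. Let $p$ be a family over a closed subgerm $\CB\subset\CB_1$, whose germ along its singular set is identified with $y|_\CB$. Then for some $m$, the family $p$ extends to a chart over $\CB_1\times(\BC^m,0)$, and the identification extends to one with the pullback of $y$.
\end{lem}

\begin{proof}
A point of a model is a quasimap on a disjoint union of copies of $C$. We write the proof for one copy; the general case is the same. We may assume that $F$ is nonempty, by adding a nonsingular point, near which every family is trivial.

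By Beauville--Laszlo gluing, a deformation of a quasimap over an Artin ring consists of a deformation on the formal neighborhood of $F$, a deformation of $\CP_S$ on the affine curve $C\setminus F$, and an isomorphism of $S$-bundles on the punctured formal disks. On affine schemes, $S$-bundles and their isomorphisms lift along nilpotent thickenings. This proves the first statement.

For the second, cover $C$ by small closed disks around $F$ and the complement $C'$ of smaller open disks, overlapping in annuli. Both $C'$ and the annuli are compact Stein sets. Near such a set, an isomorphism between two families of $S$-bundles extends from a closed subgerm of the base. To see this, embed the bundle of isomorphisms in a vector bundle, extend by Cartan's Theorem B, and apply a fiberwise holomorphic retraction.

It follows that the $S$-bundle of $p$ on $\CB\times C'$ is pulled back from $C'$, so it extends over $\CB_1$. Its identification with $y$ on the annuli extends too. Gluing gives a family over $\CB_1$.

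Let $z=p(b)$, and let $\fs_z\subset\fg_{\CP_G}$ be the coherent sheaf of infinitesimal automorphisms preserving $\sigma$. Choose meromorphic sections $\xi_1,\dots,\xi_m$ of $\fs_z$ on the disks, with poles only in $F$, whose classes span $H^1(C,\fs_z)$. Composing the gluing map with $\exp(\sum a_i\xi_i)$ gives a family over $\CB_1\times\BC^m$.

We check that it is formally smooth. Let $R'\to R$ be a small extension of Artin rings with kernel $\mathfrak j$. Suppose given an $R$-point of the base and a lift $z'$ to $R'$ of its image. By versality we can lift the point so that its image $z''$ agrees with $z'$ on the formal neighborhood of $F$. The two lifts also agree on $C\setminus F$, so they differ by a class in $H^1(C,\fs_z)\otimes\mathfrak j$. Changing the coordinates $a_i$ by elements of $\mathfrak j$ removes this class.
\end{proof}

For (2), let $p,p'$ be matched families over $\CB$. Lift $p$ to a chart. After multiplying the chart by a smooth germ, we may assume that the lift is a closed embedding. Apply the lemma to $p'$ and the germ of this chart. Given two extensions $\CB_1,\CB_2$ of a matching of points, apply this result to the union of $\CB_1$ and $\CB_2$ glued at their base points.

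For (3), let $\CB_0$ be the fiber over $c\in C$ of a chart of $Z$, and choose a coordinate at $c$. Define a germ over $\CB_0\times(\BC,0)$ by translating the data near $c$ by $a\in\BC$, and leaving the data at the other singular points fixed. This germ is versal. The lemma gives a chart $\CB_0\times\BC\times\BC^m$ on which $a$ is the projection to $C$, and on which the preimage of $Z^\kappa$ is independent of $a$. So $\CI^\kappa$ is locally trivial over $C$.
\end{proof}

Part (2) will be used as follows. Suppose that to each matching of charts we have attached an isomorphism between the pullbacks of given sheaves, compatibly with pullback along maps of charts. Then the induced isomorphism of stalks at the base point depends only on the matching of points.

\subsection{Local sheaves}

Call a split complex on a model \emph{admissible} if it is supported on some $\CZ^N$, is semisimple of geometric origin, and the general point of the support of each simple constituent is defect-free and unramified.

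A map between direct sums of intersection cohomology sheaves is the same as a collection of maps between their generic local systems, one for each support. This gives a principle which we use both on models and on charts.

\medskip
\noindent$(*)$ \emph{Let $\Omega$ be a set containing a dense Zariski open subset of the support of every constituent of two split complexes. A morphism between them is determined by its stalks on $\Omega$. If a collection of maps of stalks on $\Omega$ is induced by a morphism near each point of $\Omega$, then it is induced by a global morphism.}
\medskip

A \emph{local structure} on an admissible complex $\CF$ on $Z$ assigns to each matching $\tau:z\to z'$ of defect-free points an isomorphism $\tau_*:\CF_z\to\CF_{z'}$. We require that $\tau_*$ be compatible with composition, and be the tautological map when $\tau$ comes from an isomorphism of quasimaps. We also require that for each matching of charts $p,p'$ at a defect-free point, some isomorphism of split complexes $p^*\CF\simeq p'^*\CF$ induce the maps $\tau_*$ at all nearby defect-free points.

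Let $\catp$ be the category of admissible complexes on $Z$ which are ULA over $C$ and have a given local structure. Its morphisms, which we call \emph{local}, are those commuting with all $\tau_*$. It is closed under direct summands. Matched charts have the same preimage of $Z^\kappa$, so $\CI^\kappa$ is canonically an object of $\catp$.

For $\CF\in\catp$ and a model $\CZ\subset Z\times Z_\emptyset\times\dots\times Z_\emptyset$, put
$$
\CF_\CZ=\CF\boxtimes\CI_\emptyset\boxtimes\dots\boxtimes\CI_\emptyset .
$$

\begin{lem}\label{lemextend}
The maps $\tau_*$ extend to isomorphisms between the stalks of the $\CF_\CZ$ for all matchings of points of these models, compatibly with composition and with local morphisms. For every matching of families, they are induced by an isomorphism pulled back from an isomorphism of split complexes on a chart.
\end{lem}

\begin{proof}
Consider a matching of charts. Near a defect-free point, the additional quasimaps lie in the smooth stack $\Bun_S$. There we have a matching of charts of $Z$, and hence an isomorphism. By $(*)$ these isomorphisms extend uniquely over the whole chart. Uniqueness makes the result compatible with composition, local morphisms, and maps of charts. Now apply Proposition~\ref{propmatch}(2).
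\end{proof}

\begin{lem}\label{lemsplit}
For $\CF\in\catp$, the space $\Hom_\catp(\CI,\CF)$ is finite-dimensional, and each of its nonzero elements has a left inverse. Moreover $\End_\catp(\CI)=\BC$.
\end{lem}

\begin{proof}
We may replace $\CF$ by the sum of those constituents whose support is the closure of a component of $Z^0=C\times\Bun_S$. Let $z_c\in Z^0$ be the trivial $S$-bundle with marked point $c$. Let $\CL$ be the total cohomology sheaf of the pullback of $\CF$ under $c\mapsto z_c$. It carries an action of $\pi_0(S)$.

Trivializing $\CP_S$ near the marked point matches any family in $Z^0$ with a family of points $z_c$. So $\CF|_{Z^0}$ is locally pulled back from $C$. Being ULA, it is locally constant. Since it is semisimple, so is its restriction $\CL$ to the factor $C$.

A matching of $z_c$ with itself is an $S$-valued germ $g(t)$. The family $g(at)$ joins it to $g(0)$, so it acts on $\CL_c$ through $\pi_0(S)$. Hence $\CF|_{Z^0}$, with its local structure, is the twist of $\CL$ by the fiber at $c$ of the induced $\pi_0(S)$-bundle. Local morphisms between $\CI$ and $\CF$, in either direction, are thus the $\pi_0(S)$-equivariant maps between $\BC_C$ and the even part of $\CL$. The lemma follows because $\pi_0(S)$ is finite.
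\end{proof}

\section{Fusion}\label{sfusion}

\subsection{Convolution at several points}

Let $\CF\in\catp$, let $1\in I$, and let $V_I$ be a collection of representations of $\chG$. For a model $\CZ$ with $1\in I_1$, let $\CZ_1\subset Z\times Z_\emptyset^{k-1}$ be the model with the same number of factors. We have a diagram
$$
\CZ\xleftarrow{\ h^\leftarrow\ }\wt\CZ\xrightarrow{\ h^\rightarrow\ }\CZ_1 .
$$
Here $\wt\CZ$ classifies a point of $\CZ$ together with a modification of its bundles at their marked points, after which the only pole is at $c_1$. The map $h^\leftarrow$ is ind-proper, since the absence of a pole is a closed condition. The map $h^\rightarrow$ exhibits $\wt\CZ$ as an open part of a bundle of Beilinson--Drinfeld Grassmannians.

The twisted product $\CG=\CA_{V_I}\wt\boxtimes\,\CF_{\CZ_1}$ is ULA over $C^I$. So its perverse pieces are middle extensions from the complement of the diagonals, where they are semisimple of geometric origin. We may thus form the split complex $\gr h^\leftarrow_!\CG$. For $\CZ=Z_I$ we call it $\CF\star V_I$. For a general model it is
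\begin{equation}\label{eqprod}
(\CF\star V_{I_1})\boxtimes(\CI\star V_{I_2})\boxtimes\dots\boxtimes(\CI\star V_{I_k}),
\end{equation}
where an empty part contributes $\CI_\emptyset$. Its underlying perverse sheaf is
$$
\bigoplus_n{}^pH^{-n}(h^\leftarrow_!\CG^\flat),
$$
and we call $n$ the \emph{Hecke degree}. The part of $\CI^\theta\star V^\lambda$ of Hecke degree $n$ is thus the coefficient of $[n]$ in $H^\lambda_G(\IC_Z^{\leq\theta})$.

By the decomposition theorem each perverse piece of $\CF\star V_I$ is ULA over $C^I$. Therefore its restriction to a diagonal is obtained by tensoring the corresponding representations, and this preserves Hecke degrees.

\begin{prop}\label{propfact}
The complexes \eqref{eqprod} are admissible. A matching of charts in any two models induces an isomorphism between their pullbacks which preserves the Hecke degree, and whose stalks depend only on the matchings of points. These isomorphisms are functorial in $\CF$ and $V_I$. They are compatible with composition, with products of matchings, and with restriction to diagonals.
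\end{prop}

\begin{proof}
Let $p,p'$ be matched charts with base $\CB$. Modifications and their poles depend only on germs at the marked points. So the matching identifies the two pullbacks of the Hecke correspondences; call the result $\wt\CB$. It also identifies the two sheaves $\CA_{V_I}$ on $\wt\CB$, and it matches the two families of modified quasimaps.

Lemma~\ref{lemextend} now gives, locally on $\wt\CB$, an isomorphism between the two pullbacks of $\CG$. It takes perverse pieces to perverse pieces, so it is an isomorphism of split complexes. Its stalks are prescribed, so these local isomorphisms glue. Push the result forward to $\CB$ and apply $\gr$. The Hecke degree is preserved because we started from an isomorphism of the underlying perverse sheaves. The remaining compatibilities, including that with maps of charts, follow from proper base change and the prescription of the stalks on $\wt\CB$. The statement about stalks then follows from Proposition~\ref{propmatch}(2).

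It remains to show that a general point $z$ of the support $W$ of a constituent of $\CF\star V_I$ has no defect. Near $z$, the singular sets of the points of $W$ form disjoint sections of $W\times C$. Suppose $z$ has a defect $x$. By Proposition~\ref{propmatch}, a chart at $z$ is matched with a chart of $Z_I\times Z_\emptyset$ in which $x$ is assigned to the second factor. On this chart $W$ is a union of supports of constituents of $(\CF\star V_I)\boxtimes\CI_\emptyset$. Along any such support the second quasimap is generically defect-free. But all points of $W$ near $z$ have a defect near $x$, a contradiction.
\end{proof}

In particular, $\CF\star V$ is an object of $\catp$ for every representation $V$.

\subsection{Tensor product of morphisms}\label{sstensor}

Suppose given local morphisms
$$
\phi:\CF\star V\to\CF'\star V',\qquad\psi:\CI\star W\to\CI\star W'.
$$
Match an unramified defect-free point of $Z_{\{1,2\}}$ having $c_1\neq c_2$ with a point of $Z\times Z$, and transport $\phi\boxtimes\psi$ to the stalks there. Two choices differ by a product of matchings, so the result does not depend on the choice. By Proposition~\ref{propmatch}(2) it is locally induced by a morphism. No constituent lies over the diagonal, so $(*)$ gives a morphism
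$$
\CF\star(V,W)\to\CF'\star(V',W')
$$
which commutes with all matchings of charts. Its restriction to the diagonal is a local morphism
$$
\phi\otimes\psi:\CF\star(V\otimes W)\to\CF'\star(V'\otimes W').
$$

This operation is bilinear and compatible with composition, and $\phi\otimes\id_\CI=\phi$. It agrees with the functoriality of $\star$ when $\phi$ and $\psi$ come from maps $\CF\to\CF'$, $V\to V'$ and $W\to W'$. When $\CF=\CF'=\CI$, the construction is symmetric in the two marked points, so it commutes with the symmetry of $\Rep(\chG)$.

It is also associative. Define a morphism on $Z_{\{1,2,3\}}$ from $\phi\boxtimes\psi\boxtimes\psi'$ in the same way. By $(*)$, wherever $c_3\notin\{c_1,c_2\}$ it is the product of the two-point morphism with $\psi'$. Restricting first to $c_1=c_2$ and then to the small diagonal thus gives $(\phi\otimes\psi)\otimes\psi'$. Restricting first to $c_2=c_3$ gives $\phi\otimes(\psi\otimes\psi')$.

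Take $\phi$ to be the identity map $(\CF\star V)\star\BC\to\CF\star V$, and take $\psi=\id$. We obtain isomorphisms
$$
(\CF\star V)\star W\simeq\CF\star(V\otimes W)
$$
which make $\catp$ a module category over $\Rep(\chG)$. In particular the functors $\star\,V$ and $\star\,V^*$ are adjoint.

Finally, let $\delta_V$ be the endomorphism of $\CI\star V$ given by the Hecke degree. It is local by Proposition~\ref{propfact}. Hecke degrees add in external products, so
\begin{equation}\label{eqdelta}
\delta_{V\otimes W}=\delta_V\otimes\id+\id\otimes\,\delta_W,
\end{equation}
and the Hecke degree on $\CF\star W$ is $\id_\CF\otimes\,\delta_W$.

\subsection{The subgroup $\chH$}

\begin{thm}\label{thmtann}
There are a reductive subgroup $\chH\subset\chG$, possibly disconnected, and a fully faithful functor
$$
\Rep(\chH)\to\catp,\qquad L\mapsto\CF_L,
$$
with $\CF_V=\CI\star V$ for $V\in\Rep(\chG)$. It takes the tensor product of $\chH$-maps between representations of $\chG$ to the product defined above. In particular $\CF_L\star V\simeq\CF_{L\otimes V}$.
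\end{thm}

\begin{proof}
By Section~\ref{sstensor}, the functor $V\mapsto\Hom_\catp(\CI,\CI\star V)$ is lax symmetric monoidal. So it has the form $V\mapsto(V\otimes R)^\chG$ for a commutative algebra $R$ with a locally finite $\chG$-action. By adjunction,
$$
\Hom_\catp(\CI\star V,\CI\star W)=\Hom_R(V\otimes R,W\otimes R)^\chG,
$$
compatibly with composition and tensor product. By Lemma~\ref{lemsplit}, $R$ has countable dimension, and every nonzero element of $(V\otimes R)^\chG$ pairs to $1$ with an element of $(V^*\otimes R)^\chG$. Hence $R$ has no nonzero proper invariant ideal.

Such an algebra is the ring of functions on an affine homogeneous space. We recall the argument; compare \cite{Ma87}. Since its dimension is countable, $R$ has a $\BC$-point. The resulting map $R\to\BC[\chG]$ is injective. Let $\chH$ be the stabilizer of the point. Choose a finitely generated invariant subalgebra $R_1$ such that the image of the point in $\Spec R_1$ also has stabilizer $\chH$. Its orbit is open and dense, and the ideal of the complement generates the unit ideal of $R$. We get maps
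$$
\chG/\chH\to\Spec R\to\chG/\chH
$$
whose composition is the identity. The first is therefore a closed embedding, and hence an isomorphism. By Matsushima's theorem $\chH$ is reductive.

The displayed space of morphisms is now $\Hom_\chH(V,W)$. Every representation of $\chH$ is a summand of a representation of $\chG$, so we conclude by passing to summands.
\end{proof}

\section{Convolution}\label{sconv}

\subsection{Top terms}

For nonzero $\CF\in\catp$, let $d(\CF)$ be the maximum of $d(z)$ on its support. Let $\CF^\tp$ be the sum of the constituents whose support attains the maximum. It is a direct summand in $\catp$. By admissibility it is determined by its restriction to $Z_{(d(\CF))}$.

Write $d(L)=d(\CF_L)$. Then $d(\BC)=0$ and
\begin{equation}\label{eqsubadd}
d(L\oplus L')=\max(d(L),d(L')),\qquad d(L\otimes L')\leq d(L)+d(L').
\end{equation}
For the inequality, note that $\CF_{L\otimes L'}$ is the restriction to the diagonal of a sheaf on $Z_{\{1,2\}}$ which is generically matched with $\CF_L\boxtimes\CF_{L'}$. At the general points of its support, the poles of the $G$-span of $f$ are bounded by the divisor $d(L)c_1+d(L')c_2$. This is a closed condition.

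\begin{prop}\label{proptop}
For $\lambda\in\Lambda^+$ we have $d(V^\lambda)=\la\chi,\lambda\ra$, and $(\CI\star V^\lambda)^\tp$ is a sum of $\dim V^\lambda_\chM$ copies of $\CI^{q(\lambda)}$. The Hecke degrees of these copies are the eigenvalues of $2\chrho_M$ on $V^\lambda_\chM$. Moreover $\End_\catp(\CI^{q(\lambda)})=\BC$.
\end{prop}

\begin{proof}
Put $d=\la\chi,\lambda\ra$ and $\kappa=q(\lambda)$. By Lemma~\ref{lemfiber}, $d(V^\lambda)\leq d$. Let $z\in Z_{(d)}$ have normal loop $y$, and suppose that $h^{-1}z$ lies in the closure of $Z^0$ for some $h\in\Grb^\lambda$. The same lemma shows that $h\in\Grb^\lambda_M$, that $t^{-\lambda}y$ is normal, and that $h^{-1}z\in Z_{(0)}$. Hence $h^{-1}z\in Z^0$. By Lemma~\ref{lemtype}, $y\in t^\lambda Y(\CO)$, so $z\in Z^\kappa$. Conversely, for $z\in Z^\kappa$ every $h\in\Grb^\lambda_M$ has $h^{-1}z\in Z^0$.

So on $Z_{(d)}$ the direct image $h^\leftarrow_!(\CA_{V^\lambda}\wt\boxtimes\,\CI)$ is supported on $Z^\kappa$, with all stalks there equal to $H^*(\Grb^\lambda_M,\CA_{V^\lambda})$. The canonical map from the constant sheaf to $\CI$ induces a map from the constant sheaf with fiber $V^\lambda$ to the cohomology sheaves of this direct image. By Lemma~\ref{lemMV} it is surjective on $Z^\kappa$. Its kernel is the same subspace at every point, since changes of trivialization and of coordinate act trivially on $V^\lambda$. Hence the cohomology sheaves on $Z^\kappa$ are constant and even, of total rank $m=\dim V^\lambda_\chM$. Their trivialization is compatible with matchings.

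Looking at a smooth dense open subset of $Z^\kappa$, we see that $(\CI^\kappa)^{\oplus m}$ is a summand of $(\CI\star V^\lambda)^\tp$ in $\catp$. The stalks of $\CI^\kappa$ on $Z^\kappa$ are nonzero. Comparing dimensions shows that there is no other summand, and that these stalks are one-dimensional. In particular the irreducible components of $Z^\kappa$ are disjoint.

Each fiber $\Grb^\lambda_M$ maps to a single component of $Z^0$. So by Lemma~\ref{lemMV} the Hecke degrees are as stated up to a shift. The shift is zero because $H^\lambda_G(\IC_Z^{\leq0})$ is Verdier self-dual.

A local endomorphism of $\CI^\kappa$ is now a locally constant function on $Z^\kappa$ which is invariant under matchings. Pull it back to the part of the Hecke correspondence lying over $Z^\kappa$. This part is open in a bundle over $Z^0$ with irreducible fibers, and meets every fiber by \eqref{eqgrow}. So the function descends to a local endomorphism of $\CI$. It is constant by Lemma~\ref{lemsplit}.
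\end{proof}

Thus $\CI^{q(\lambda)}=\CF_{L^\lambda}$ for an irreducible representation $L^\lambda$ of $\chH$. Two of these are isomorphic exactly when $q(\lambda)=q(\lambda')$.

\begin{prop}\label{proptrans}
Let $\lambda\in\Lambda^+$ be central in $M$, and put $T_\lambda(\CF)=(\CF\star V^\lambda)^\tp$.

(1) We have $d(\CF\star V^\lambda)=d(\CF)+\la\chi,\lambda\ra$. The functor $T_\lambda$ is fully faithful on objects of $\catp$ with $\CF=\CF^\tp$ and a given value of $d(\CF)$.

(2) For $\theta\in\Lambda_X^+$ we have $T_\lambda(\CI^\theta)\simeq\CI^{\theta+q(\lambda)}$.

(3) If $\CF=\CF^\tp$ and $T_\lambda(\CF)\simeq\CI^\kappa$, then $\theta=\kappa-q(\lambda)$ lies in $\Lambda_X^+$, and $\CF\simeq\CI^\theta$.
\end{prop}

\begin{proof}
Put $d=d(\CF)$ and $d'=d+\la\chi,\lambda\ra$. Let $\wt Z$ be the stack of pairs $(z',h)$ with $z'\in Z_{(d')}$, $h\in\Grb^\lambda$ and $d(h^{-1}z')\leq d$. By Lemma~\ref{lemfiber} we have maps
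$$
Z_{(d')}\xleftarrow{\ h^\leftarrow\ }\wt Z\xrightarrow{\ h^\rightarrow\ }Z_{(d)}.
$$
Since $\Grb^\lambda_M$ is the single point $t^\lambda$, the proper map $h^\leftarrow$ has at most one point in each fiber, and $h$ always lies in the open orbit of $\Grb^\lambda$. By \eqref{eqgrow}, the fibers of $h^\rightarrow$ are nonempty open subsets of a $G(\CO)$-orbit. So $h^\rightarrow$ is smooth and surjective with connected fibers.

Hence $h^\leftarrow_!h^{\rightarrow*}$ is fully faithful on perverse sheaves, and it computes $T_\lambda$ on $Z_{(d')}$. It identifies the stalk of $T_\lambda(\CF)$ at $z'$ with that of $\CF$ at $h^{-1}z'$, compatibly with matchings. Every matching in $Z_{(d)}$ lifts to $\wt Z$. So a morphism is local if its image under $T_\lambda$ is. This proves (1).

In terms of normal loops, $h^\rightarrow$ is $y\mapsto t^{-\lambda}y$. By Lemmas~\ref{lemfiber} and~\ref{lemtype}, the preimage of $Z^\theta$ maps onto $Z^{\theta+q(\lambda)}$. This gives (2).

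In (3), the stratum $Z^\kappa$ is the support of $T_\lambda(\CF)$ in $Z_{(d')}$, so it is a union of fibers of $h^\rightarrow$. For $x\in Y$, a modification of the constant quasimap $x$ gives a point of $Z^\kappa$ with loop $t^\kappa x$. Its image under $h^\rightarrow$ has loop $t^\theta x$. Applying \eqref{eqgrow} at a general point of the same fiber gives
$$
d_{t^\theta x}(\varphi)+\la\chi_\varphi,\lambda\ra\leq\la\chi_\varphi,\kappa\ra
$$
for every eigenfunction $\varphi$. By Lemma~\ref{lemtype}, $\theta\in\Lambda^+_X$. Now use (1) and (2).
\end{proof}

\subsection{The maximal torus}

We regard the weight $\chi$ as a cocharacter of $\chT$. Its centralizer in $\chG$ is $\chM$.

\begin{prop}\label{proptorus}
After conjugating $\chH$ in $\chG$, we have $\chH\cap\chM=\chA$. The eigenspace of $\chi$ in $L^\lambda$ with the largest eigenvalue is a line on which $\chA$ acts by $q(\lambda)$, and evaluation on this line identifies $\Hom_\chH(L^\lambda,V^\lambda)$ with $V^\lambda_\chM$.
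\end{prop}

\begin{proof}
{\em Step 1.} For a rational cocharacter $\xi$ of $\chH$, let $d_\xi(L)$ be its largest eigenvalue on $L$. We claim that there is such a $\xi$, conjugate to $\chi$ in $\chG$, with $d_\xi(L)\leq d(L)$ for all $L$. The cocharacters of $\chH$ conjugate to $\chi$ form finitely many $\chH$-classes. So it is enough to treat a finite set $\Pi$ of irreducible representations $L$.

Let $\lambda_1,\dots,\lambda_s$ generate the monoid $\Lambda^+$, and let $\lambda_0$ be their sum. We may assume that $\Pi$ contains all constituents of $V^{\lambda_0},\dots,V^{\lambda_s}$. Write $\BC[\chH]_L$ for the space of matrix coefficients of $L$. Let $R\subset\BC[\chH][t^{\pm1}]$ be generated by $t$ and the spaces $t^{d(L)}\BC[\chH]_L$ with $L\in\Pi$. Then $R[t^{-1}]=\BC[\chH][t^{\pm1}]$, and \eqref{eqsubadd} gives
$$
R\subset\bigoplus_{L\text{ irreducible}}t^{d(L)}\BC[t]\cdot\BC[\chH]_L .
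$$
Let $N=t^{\la\chi,\lambda_0\ra}\BC[\chH]_{V^{\lambda_0}}\subset R$. Its power $N^n$ contains $t^{n\la\chi,\lambda_0\ra}\BC[\chH]_{L^{n\lambda_0}}$. Since $d(L^{n\lambda_0})=n\la\chi,\lambda_0\ra$, it is not contained in $tR$.

So $\Spec R$ has a closed point at which $t$ vanishes and $N$ does not. An arc through this point, on which $t$ is not identically zero, gives an element $h\in\chH(\BC((t^{1/e})))$ for some $e$. The pole order of $h$ on each $L\in\Pi$ is at most $d(L)$, and on $V^{\lambda_0}$ it equals $\la\chi,\lambda_0\ra$. By the Cartan decomposition there is a $\xi$ such that the pole order of $h$ on any $L$ is $d_\xi(L)$. The dominant $\chG$-conjugate $\xi^+$ satisfies $\la\xi^+,\lambda_i\ra\leq\la\chi,\lambda_i\ra$ for all $i$, with equality for $\lambda_0=\lambda_1+\dots+\lambda_s$. So $\xi^+=\chi$.

{\em Step 2.} Conjugate $\chH$ so that $\xi=\chi$. The eigenspace of $\chi$ in $V^\lambda$ with eigenvalue $\la\chi,\lambda\ra$ is $V^\lambda_\chM$. Every constituent $L\not\simeq L^\lambda$ of $V^\lambda$ has $d_\chi(L)\leq d(L)<\la\chi,\lambda\ra$, and $L^\lambda$ occurs $\dim V^\lambda_\chM$ times. Therefore the top eigenspace of $L^\lambda$ is a line, and $V^\lambda_\chM$ is its tensor product with $\Hom_\chH(L^\lambda,V^\lambda)$.

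Thus $\chH\cap\chM$ acts on each $V^\lambda_\chM$ by a character depending only on $q(\lambda)$. These representations of $\chM$ are jointly faithful, so $\chH\cap\chM$ is central in $\chM$. Every element of $\ker q$ is a difference of dominant coweights, so $\chH\cap\chM\subset\chA$. In particular the identity component $T_H$ of $\chH\cap\chM$ is a maximal torus of $\chH$, and $\chi$ is regular in it.

At most $|\pi_0(\chH)|$ irreducible representations of $\chH$ have a given highest weight on $T_H$. Suppose a nonzero $\nu\in\Lambda_{A_0}$ is trivial on $T_H$. For $\lambda$ deep in $\Lambda^+$, arbitrarily many of the elements $q(\lambda)+j\nu$ lie in $q(\Lambda^+)$. They give distinct irreducible representations with the same highest weight, a contradiction. Hence $T_H=\chA$.
\end{proof}

We use $\chi$ to choose the positive roots of $\chH$.

\subsection{Irreducible objects}

\begin{thm}\label{thmirr}
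The group $\chH$ is connected, its set of dominant weights is $\Lambda_X^+$, and $\CF_{V^\kappa_\chH}\simeq\CI^\kappa$ for all $\kappa\in\Lambda_X^+$.
\end{thm}

\begin{proof}
{\em Step 1.} Since $\chA$ is its own centralizer in $\chH$, the group $\pi_0(\chH)$ acts faithfully on $\Lambda_{A_0}$, preserving the dominant weights of the identity component $\chH^0$. If $q(\lambda)$ has trivial stabilizer, then $L^\lambda$ is induced from the irreducible representation of $\chH^0$ with highest weight $q(\lambda)$.

Let $L$ be irreducible. Then $\CF_L=\CF_L^\tp$, since $\CF_L$ is indecomposable. Choose $\lambda\in\Lambda^+$ central in $M$ such that $q(\lambda)+\nu$ lies in $q(\Lambda^+)$ and has trivial stabilizer, whenever $\nu$ is zero or a weight of $L$. This is possible because each $\nu$ has an $M$-dominant lift to $\Lambda$, and because the central coweights of $M$ map to a subgroup of finite index in $\Lambda_{A_0}$. By the projection formula for induction, every constituent of $L\otimes L^\lambda$ is some $L^{\lambda'}$, with $q(\lambda')=q(\lambda)+\nu$ for a weight $\nu$ of $L$.

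By Proposition~\ref{proptrans}(1) we have $d(L\otimes V^\lambda)=d(L)+\la\chi,\lambda\ra$. By \eqref{eqsubadd}, only the summands $L\otimes L^\lambda$ of $L\otimes V^\lambda$ can attain this value. So $T_\lambda(\CF_L)$ is a sum of objects $\CI^{q(\lambda)+\nu}$. Its endomorphism ring is $\BC$, so there is just one summand. Proposition~\ref{proptrans}(3) now gives
$$
\nu\in\Lambda_X^+,\qquad\CF_L\simeq\CI^\nu .
$$

If $\chH^0$ acts trivially on $L$, then $\nu=0$, and so $L$ is trivial. Thus $\chH$ is connected. For general $L$ with highest weight $\kappa$, the tensor product $L\otimes L^\lambda$ contains the representation of highest weight $\kappa+q(\lambda)$. The value of $\chi$ on the weights of $L$ is largest at $\kappa$ alone, so $\nu=\kappa$.

{\em Step 2.} It remains to show that each $\theta\in\Lambda_X^+$ is dominant. Choose $\lambda\in\Lambda^+$ central in $M$ with $\theta+q(\lambda)=q(\lambda')$ for some $\lambda'\in\Lambda^+$. By Proposition~\ref{proptrans}(2) there is a nonzero morphism $\CI^\theta\star V^\lambda\to\CF_{L^{\lambda'}}$. By adjunction there is a nonzero morphism
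$$
\CI^\theta\to\CF_{L^{\lambda'}\otimes(V^\lambda)^*}.
$$
By Step 1 the target is a sum of objects $\CI^\kappa$ with $\kappa$ dominant. The strata are disjoint, so $\theta$ is one of these $\kappa$.
\end{proof}

\subsection{The grading}

\begin{prop}\label{propgrading}
After a further conjugation by an element of $\chM$, the group $\chH$ commutes with $2\chrho_M$, and $\delta_V$ corresponds to the action of $2\chrho_M$ on $V$.
\end{prop}

\begin{proof}
By \eqref{eqdelta}, the Hecke degree is a tensor grading of the restriction functor $\Rep(\chG)\to\Rep(\chH)$. It is therefore given by a cocharacter $\delta$ of the centralizer of $\chH$, which is contained in $\chM$. By Propositions~\ref{proptop} and~\ref{proptorus}, $\delta$ and $2\chrho_M$ have the same eigenvalues on $V^\lambda_\chM$ for all $\lambda\in\Lambda^+$. So they are conjugate in $\chM$. Conjugation by $\chM$ fixes $\chA$ pointwise, so the preceding results are unaffected.
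\end{proof}

\subsection{The roots}

By Theorem~\ref{thmirr} and \eqref{eqcone}, the simple coroots of $\chH$ are positive multiples of the elements of $\Sigma$. To see that the multiples equal $1$, we produce more elements commuting with $\chH$.

\begin{lem}\label{lemcentral}
Let $\epsilon$ be a character of the stabilizer of a point $x\in Y$. There is an element $a\in\on{Lie}\chT$, commuting with $\chH$ and $\chM$, such that $\la a,\zeta\ra=\pm\la\epsilon,\zeta\ra$ for all $\zeta\in\ker q$.
\end{lem}

\begin{proof}
Take $S$ to be the stabilizer of $x$. Let $\deg_\epsilon$ be the locally constant function on $\Bun_S$ given by the degree of the line bundle induced by $\epsilon$. Multiplication by $\deg_\epsilon$ is an endomorphism of the split complex $\CI$. It induces endomorphisms $\partial_V$ of $\CI\star V$, which need not be local. On the complexes \eqref{eqprod} we likewise use the sum of the degrees of the factors.

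A matching of charts changes $\partial$ only by a scalar. Indeed, trivialize the line bundles compatibly on small circles around the singular set. The degree is then the sum of a contribution from inside the circles and one from outside. The first is the same for matched modifications. The second is independent of the modification and constant on the chart.

It follows that for a local morphism $\phi:\CI\star V\to\CI\star W$, the morphism
$$
D\phi=\partial_W\phi-\phi\,\partial_V
$$
is local. The operator $D$ kills maps of $\chG$-modules, and satisfies the Leibniz rule for both composition and tensor product. So it defines a $\chG$-invariant derivation of $\BC[\chG/\chH]$. As $\chH$ is reductive, this derivation comes from an element $a\in\on{Lie}\chG$ commuting with $\chH$, and $D\phi=[a,\phi]$. In particular $a\in\on{Lie}\chM$.

Fix a component of a stratum $Z^\kappa$. The multiplicity space of its intersection cohomology sheaf in $\CI\star V$ is $\Hom_\chH(V^\kappa_\chH,V)$. The operators $\partial_V-a$ on these spaces commute with all $\chH$-maps $V\to W$. So they act by a scalar independent of $V$.

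Let $z$ be a point of the component, with a normal loop, and let $V=V^\mu$ with $q(\mu)=\kappa$. The multiplicity space is $V^\mu_\chM$. By the proof of Proposition~\ref{proptop}, $\partial_V$ acts on it by the scalar $\deg_\epsilon(t^{-\mu}z)$. So $a$ acts by a scalar on every $V^\mu_\chM$. Hence $a$ is central in $\on{Lie}\chM$, and
$$
\deg_\epsilon(t^{-\mu}z)-\la a,\mu\ra
$$
is the same for all dominant $\mu$ with $q(\mu)=\kappa$.

Choose $\lambda$ so that $\lambda$ and $\lambda+\zeta$ are dominant. Let $z$ be the modification of the constant quasimap $x$ with loop $t^\lambda x$. Then $t^{-\lambda}z$ is the trivial $S$-bundle, and $t^{-\lambda-\zeta}z$ is its modification by $t^{-\zeta}\in S(\CK)$. Their degrees differ by $\pm\la\epsilon,\zeta\ra$.
\end{proof}

\begin{prop}\label{proproots}
The simple coroots of $\chH$ are the elements of $\Sigma$.
\end{prop}

\begin{proof}
Let $\eta\in\Lambda_{A_0}$ be a simple root of $\chH$, with coroot $k\gamma$, where $\gamma\in\Sigma$ and $k>0$. Let $R_\gamma$ be the set of roots $\beta$ of $G$ with
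$$
q(\beta^\vee)=\eta,\qquad\la\chrho_M,\beta^\vee\ra=0 .
$$
They are positive since $\la\chi,\eta\ra>0$. No coroot is killed by both $q$ and $\chrho_M$. So for distinct $\beta,\beta'\in R_\gamma$, the difference $\beta^\vee-\beta'^\vee$ is not a coroot. Hence $R_\gamma$ is a basis of a root subsystem.

By Proposition~\ref{propgrading}, the root vectors of $\chH$ for $\pm\eta$ are combinations of root vectors of $\chG$ for the $\pm\beta^\vee$ with $\beta\in R_\gamma$. Taking their bracket gives
\begin{equation}\label{eqcoroot}
k\gamma=\sum_{\beta\in R_\gamma}p_\beta\,\beta .
\end{equation}
Since $\la k\gamma,\beta^\vee\ra=2$ for all $\beta\in R_\gamma$, this is the sum of the positive roots of the subsystem. So the $p_\beta$ are positive integers, and each $\beta\in R_\gamma$ is supported in the support of $\gamma$. As $\gamma$ is primitive in the root lattice, $k$ is an integer dividing $2$.

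Suppose $k=2$. Roots are primitive, so $R_\gamma$ contains two distinct elements $\beta,\beta'$. They satisfy the hypotheses of Proposition~\ref{propchar}. Let $x,\epsilon,\zeta$ be as there, and let $a$ be given by Lemma~\ref{lemcentral}. Since $p_\beta$ and $p_{\beta'}$ are nonzero, the root vector for $\eta$ involves both $\beta^\vee$ and $\beta'^\vee$. It commutes with $a$, so $a$ vanishes on both. Also $a$ vanishes on the coroots of $M$. Hence $\la a,\zeta\ra=0$, which contradicts $\la\epsilon,\zeta\ra\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
The group $\chH$ has the stated properties by Theorem~\ref{thmirr} and Propositions~\ref{proptorus}, \ref{propgrading} and~\ref{proproots}. By Theorems~\ref{thmtann} and~\ref{thmirr},
$$
\CI^\theta\star V^\lambda\simeq\CF_{V^\theta_\chH\otimes V^\lambda}
\simeq\bigoplus_{\kappa\in\Lambda^+_X}\CI^\kappa\otimes
\Hom_\chH(V^\kappa_\chH,V^\theta_\chH\otimes V^\lambda).
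$$
The Hecke degree on the left is $\id\otimes\,\delta_{V^\lambda}$. By Proposition~\ref{propgrading}, its part of degree $n$ corresponds to $V^\theta_\chH\otimes V^\lambda(n)$. This computes ${}^pH^{-n}(H^\lambda_G(\IC_Z^{\leq\theta}))$. The decomposition theorem identifies the complex with the sum of its shifted perverse cohomology sheaves.
\end{proof}

\section{Complements}\label{scompl}

The sheaves $\IC_Z^{\leq\kappa}$ do not depend on the choice of $f$. If $f'$ is another choice, then by Lemma~\ref{lemtype} the stratum defined by $ff'$ is a nonempty open substack of the strata defined by $f$ and by $f'$. Its sheaf is a nonzero summand in $\catp$ of each of theirs, and these are indecomposable by Theorem~\ref{thmirr}.

Theorem~\ref{thmmain} also holds on the substack ${}'Z$ of quasimaps with trivial generic $\pi_0(S)$-bundle, which is considered in \cite{GN09,GN10}. Indeed, modifications at $c$ do not change this bundle, and its isomorphism class is constant on the closure of each component of $Z^\kappa$. Every irreducible representation of $\chH$ occurs in some $V^\lambda$, so every stratum $Z^\kappa$ occurs in some $H^\lambda_G(\IC^{\leq0}_Z)$. For spherical $X$ this is the statement expected in \cite{GN10}.

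Next we compare $\chH$ with the group of \cite{KS17}. By \eqref{eqcoroot} with $k=1$, we have $|\gamma|^2=\sum p_\beta|\beta|^2$. If $\gamma$ is a root, it is a short root of its support, so $R_\gamma=\{\gamma\}$. In the two remaining lines $D_n$ and $B_3$ of the list, orthogonality to $\chrho_M$ gives
$$
R_\gamma=\{e_1-e_n,\ e_1+e_n\}\qquad\text{and}\qquad R_\gamma=\{e_1+e_3,\ e_2\}.
$$
These are the associated roots of \cite{SV17}. Knop and Schalke show that their coroots, taken over all $\gamma$, are the simple roots of a subgroup of $\chG$, and so are linearly independent. The image in $\chG$ of their dual group is generated by $\chA$ and by $\mathfrak{sl}_2$-triples of the same form as ours, with possibly different nonzero coefficients. By linear independence, an element of $\chT$ carries one set of coefficients to the other. So $\chH$ is conjugate to this image.

Finally, we comment on the one hypothesis that remains. The dense orbit is what makes $Z$ a model for the loop space, through Lemma~\ref{lemversal}, and we prove nothing about quasimaps without it. However, for any irreducible affine $G$-variety, a general orbit has the same space $\Xi\otimes\mathbb Q$ and the same little Weyl group \cite[Satz 6.5]{K90}. Applying Theorem~\ref{thmmain} to the closure of such an orbit therefore realizes the Knop--Schalke subgroup of every irreducible affine $G$-variety through Hecke operators.

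\end{document}
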